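# Non-uniform black strings: existence at every non-uniformity, and pinch-off to the double cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every spacetime dimension $D\ge5$ we construct static vacuum black strings with Kaluza–Klein asymptotics whose horizon radius varies along the compact direction. They form a connected set issuing from the Gregory–Laflamme point, on which the ratio of the largest to the smallest horizon radius takes every value in $[1,\infty)$. As this ratio tends to infinity, the horizon pinches off at finite temperature and finite circle length. The geometry at the waist converges to the Ricci-flat cone over $S^2\times S^{D-3}$, as conjectured by Kol.

## 1. Introduction

Put $m=D-3\ge2$ and $n=m-1$. Let $q$ be a metric on $\Sigma=[0,\infty)\times S^1$, and let $R>0$ and $N\ge 0$ be functions on $\Sigma$, with $N$ vanishing exactly on the *horizon* $\partial\Sigma$. Consider
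$$g=N^2d\tau^2+q+R^2g_{S^m},\qquad \tau\in\mathbb R/2\pi\mathbb Z. \tag{1.1}$$
We call $g$ a **black string** if the following hold.

1. It is a smooth complete Ricci-flat metric on $M=\mathbb R^2\times S^1\times S^m$. In particular $|\nabla N|=1$ on the horizon.
2. The end of $\Sigma$ has coordinates $(r,y)\in(r_*,\infty)\times\mathbb R/L\mathbb Z$ in which $q-dr^2-dy^2$, $R/r-1$ and $N/N_\infty-1$ are $O(r^{-n})$, with $l$-th derivatives $O(r^{-n-l})$. Here $N_\infty$ and $L$ are positive constants.

Then $-(N/N_\infty)^2dt^2+q+R^2g_{S^m}$ is a static vacuum spacetime asymptotic to $\mathbb R^{1,D-2}\times S^1_L$, with surface gravity $1/N_\infty$. Since $g$ is analytic, the substitution $x_2=ix_0$ in the factor $\mathbb R^2$ extends it through a regular bifurcate horizon.

The *uniform string* of radius $1$ is the product of the Schwarzschild–Tangherlini metric with a circle:
$$N=\tfrac2n\sqrt{1-R^{-n}},\qquad q=(1-R^{-n})^{-1}dR^2+dz^2 .$$
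Non-uniformity is measured by $\Lambda=R_{\max}/R_{\min}$, where the extrema are taken over the horizon. We write $h$ for the length of $\partial\Sigma$.

### Previous results

Gregory and Laflamme [GL] found numerically that the uniform string is unstable when its length exceeds a critical value $L_{GL}$. Gubser [Gu] computed a formal perturbation series for static non-uniform strings near $L_{GL}$. Wiseman [W] constructed them numerically. Later computations [KKR, S, KA] indicate that they exist for every $\Lambda$.

Kol [K1] conjectured in 2002 that the branch ends, as $\Lambda\to\infty$, at a singular solution modelled on the *double cone*
$$d\varrho^2+\frac{\varrho^2}{D-2}\big(g_{S^2}+(D-4)\,g_{S^{D-3}}\big), \tag{1.2}$$
where it meets a branch of localized black holes. This is supported by numerics [KW, S, KA] and by formal large-$D$ expansions [ES].

The rigorous results I know concern the uniform string. They are its linear instability [HW, C] and its local uniqueness in a cavity when the circle is small [AP], which builds on [APW]. To my knowledge, the existence of non-uniform black strings had not been proved in any dimension, even for $\Lambda$ near $1$.

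### Results

Unless stated otherwise, constants in $\lesssim$ and $\asymp$ depend only on $D$ and on the number of derivatives taken.

**Theorem 1.** For each $D\ge5$ there is a set $\mathcal S$ of black strings, connected for smooth convergence on compact sets, on which $\Lambda$ takes every value in $[1,\infty)$. Its only member with $\Lambda=1$ is the uniform string of length $L_{GL}$. Every other member is reflection symmetric, and $R$ increases strictly along the horizon from a single waist to a single bulge.

**Theorem 2.** Let $g\in\mathcal S$, and let $o\in M$ be a horizon point with $R(o)=R_{\min}$. Then
$$N_\infty\asymp L\asymp h\asymp R_{\max},\qquad R\asymp R_{\min}+d(\cdot,o),\qquad |\mathrm{Rm}|\lesssim R^{-2}.$$

**Theorem 3.** Let $g_i\in\mathcal S$ satisfy $\Lambda(g_i)\to\infty$, and rescale so that $R_{\max}=1$.

(a) If $s_i\to0$ and $R_{\min}(g_i)/s_i\to0$, then $(M,s_i^{-2}g_i,o)$ converges to the double cone (1.2).

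(b) A subsequence of $(M,g_i,o)$ converges to a complete space that is smooth and Ricci-flat except at $o$ and has the asymptotics of a black string. Its unique tangent cone at $o$ is (1.2).

In both cases the convergence is pointed Gromov–Hausdorff, and smooth away from $o$.

Theorem 3 is the black-string side of Kol's conjecture. We do not construct the localized black holes, and we do not claim that $\mathcal S$ is a curve.

### Method

We start from the scheme of Basulto and Kamburov [BK] for the one-phase free boundary problem, whose roots go back to Dancer [D]. One takes the product of a solution of Morse index one with a line and treats the period as a parameter. Periodic solutions then bifurcate in the direction of the ground state times a cosine. Our base solution is the Riemannian Schwarzschild metric. We place it in a cavity, as York [Y] did, and use Wiseman's conformal gauge [W].

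The new ingredients are two maximum principles for the full Einstein equations. The Jacobian of $(N,R)$, suitably normalized, solves a scalar linear elliptic equation. Also, the inequality $\langle\nabla N,\nabla R\rangle>0$ persists along continua of solutions. Together they give a nodal property in the sense of Rabinowitz [R], and estimates that are uniform in the size of the cavity and in $\Lambda$.

## 2. The equations

We double $\Sigma$ across the horizon, so that $q,R$ are even and $N$ is odd. The double is totally geodesic in $M$. Even functions on it correspond to invariant functions on $M$ of the same Hölder regularity. The symbols $\nabla,\Delta,K$ denote the connection, Laplacian and Gauss curvature of $q$. Set
$$u=\log N,\quad v=\log R,\quad W=NR^m,\quad w=\log W,\quad \mu=\tfrac{m+1}m,$$
$$P=|\nabla R|^2,\quad T=\langle\nabla u,\nabla v\rangle,\quad A=\nabla^2N/N,\quad B=\nabla^2R/R .$$
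On invariant functions, $\Delta_g=\Delta+\langle\nabla w,\nabla\cdot\rangle$. By the warped product formulas, $\mathrm{Ric}_g=0$ is equivalent to
$$\Delta_gu=0,\qquad \Delta_gv=nR^{-2},\qquad A+mB=Kq. \tag{2.1}$$
Consequently
$$\operatorname{tr}A=-mT,\qquad \operatorname{tr}B=\frac{n(1-P)}{R^2}-T,\qquad K=\frac{mn(1-P)}{2R^2}-mT. \tag{2.2}$$

### Conformal gauge

Write $q=R^2E\,|d\zeta|^2$ with $E=e^{2\Omega-2(m+1)v}$. A subscript $0$ on an operator refers to $|d\zeta|^2$. Then (2.1) is equivalent to the vanishing of
$$\begin{aligned}
\mathcal E_1&=\Delta_0W-mnEW,\\
\mathcal E_2&=\operatorname{div}_0(W\nabla_0v)-nEW,\\
\mathcal E_3&=\Delta_0\Omega-\tfrac{mn}2E+\tfrac{m(m+1)}2|\nabla_0v|^2,\\
\Phi&=W_{\zeta\zeta}-2\Omega_\zeta W_\zeta+m(m+1)Wv_\zeta^2 .
\end{aligned}$$
Here $\Phi=W(A+mB)_{\zeta\zeta}$. For arbitrary $W,v,\Omega$, differentiation gives
$$4\Phi_{\bar\zeta}=\partial_\zeta\mathcal E_1-2\Omega_\zeta\mathcal E_1+2m(m+1)v_\zeta\mathcal E_2-2W_\zeta\mathcal E_3. \tag{2.3}$$

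### A first-order system

Suppose $\nabla W\ne0$. Extend the arclength $z$ of the horizon to be constant on gradient lines of $W$. Then
$$q=|\nabla W|^{-2}dW^2+\ell^2dz^2,\qquad \ell(0,z)=1 .$$
Define
$$X=\partial_w,\quad Y=\frac{\partial_z}{\ell|\nabla w|},\quad \varepsilon=\frac{mn}{R^2|\nabla w|^2},\quad b=Xu=1-mXv,\quad \beta=-Yu=mYv,\quad j=\frac\beta W .$$
The functions $\varepsilon/W^2$, $b$, $j$ are smooth and even. The vector field $\varepsilon\nabla w=\frac{\varepsilon}{2W^2}\nabla W^2$ is smooth on $M$. From the definitions,
$$mT=|\nabla w|^2(b-b^2-\beta^2),\qquad P=\frac n{m\varepsilon}\big((1-b)^2+\beta^2\big). \tag{2.4}$$

**Proposition 4.** A solution of (2.1) with $\nabla W\ne0$ satisfies
$$Xb=Y\beta-\varepsilon b,\qquad Yb=-(X-1+\varepsilon)\beta, \tag{2.5}$$
$$X\log\varepsilon=\tfrac nm-\varepsilon+\mu(b^2-\beta^2),\qquad Y\log\varepsilon=-2\mu b\beta, \tag{2.6}$$
$$X\log(\ell|\nabla W|)=\varepsilon,\qquad X\log(\ell\sqrt\varepsilon)=\mu(b^2-\beta^2)-\tfrac bm . \tag{2.7}$$
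On $M$, including the horizon, it also satisfies
$$\Delta_gj+2\varepsilon\langle\nabla w,\nabla j\rangle+\frac{mn}{R^2}\Big(\frac nm+\varepsilon+\mu(3b^2-\beta^2)\Big)j=0. \tag{2.8}$$

*Proof.* In a conformal coordinate, $X-iY=w_\zeta^{-1}\partial_\zeta$. Thus $\Theta:=b+i\beta=u_\zeta/w_\zeta$. The first two equations in (2.1) give
$$u_{\zeta\bar\zeta}=-b|w_\zeta|^2,\qquad w_{\zeta\bar\zeta}=(\varepsilon-1)|w_\zeta|^2 .$$
Hence $(X+iY)\Theta=i\beta-\varepsilon\Theta$, which is (2.5).

Next differentiate $\varepsilon=mnEW^2/(4W_\zeta W_{\bar\zeta})$, using $\Phi=0$ and $mv_\zeta=(1-\Theta)w_\zeta$:
$$(X-iY)\log\varepsilon=\mu(1-\Theta)^2-2\mu(1-\Theta)+2-\varepsilon=\tfrac nm-\varepsilon+\mu\Theta^2 .$$
This is (2.6). The first identity in (2.7) is $\Delta w=(\varepsilon-1)|\nabla w|^2$ written in the coordinates $(w,z)$. The second follows from it and (2.6).

By (2.7), $[X,Y]=(1-\varepsilon)Y$ and $\Delta_g=|\nabla w|^2(X^2+\varepsilon X+Y^2)$. Apply $Y$ to the first equation of (2.5), and eliminate $Yb$ and $Y\varepsilon$. With $\beta=Wj$, the result is
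$$(X+2\varepsilon)(X+\varepsilon)j+Y^2j+2\mu\varepsilon b^2j=0. \tag{2.9}$$
Expanding with (2.6) gives (2.8). ∎

**Lemma 5.** If $j\equiv0$ on a coordinate rectangle $\{0\le W<W_*,\ z\in I\}$, then $g$ is part of a uniform string there.

*Proof.* By (2.6) and (2.7), the functions $R,N,\varepsilon,\ell$ depend only on $W$. So $q=ds^2+\ell(s)^2dz^2$. The $zz$-component of (2.1) reads $(W\ell')'=0$, so $\ell\equiv1$. Birkhoff's theorem identifies the remaining factor. ∎

### The negative mode

Consider the uniform string of radius $1$, and let $s$ be the distance from the horizon. Here $T>0$ and $b=n/(2mR^n-n-2)$. On this background, the substitution $\chi=|\nabla W|\,j$ turns the linear equation (2.9) into
$$\mathcal L\chi=\chi_{zz},\qquad \mathcal L=-W^{-1}\partial_sW\partial_s-\frac{2n(m+1)b^2}{R^2}. \tag{2.10}$$
This is the master operator of Kol and Sorkin [KS, K2]. It acts on even functions in $L^2(W\,ds)$.

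We have $Xb=-\varepsilon b$, and $K=0$ gives $\varepsilon=(n+2b)/m-\mu b^2$. These relations imply $\mathcal L\big((m+1)b-1\big)=0$. This solution changes sign at $R^n=(n+2)/2<2^n$. Hence for $R_1\ge2$ the lowest Dirichlet eigenvalue of $\mathcal L$ on $\{R<R_1\}$ is negative. We call it $-\omega_1^2$. It is simple, with a positive eigenfunction $\varphi_1$.

As $R_1\to\infty$, $-\omega_1^2$ decreases to the bottom $-\omega_{GL}^2$ of the spectrum on the half-line. The Gregory–Laflamme length is $L_{GL}=2\pi/\omega_{GL}$.

## 3. Maximum principles and a curvature bound

A *cavity solution* is a smooth Ricci-flat metric (1.1) on $\overline{\mathbb D}^2\times S^1\times S^m$ for which $N$ and $R$ take constant values $N_1,R_1$ on the boundary. We call the boundary the *wall*, and put $W_1=N_1R_1^m$.

**Lemma 6.** A cavity solution has $T>0$ on the wall and $P<1$ everywhere.

*Proof.* Let $e_1,e_2$ be the outer normal and the tangent of the wall in $\Sigma$. The function $u$ is harmonic and tends to $-\infty$ at the horizon, and $v$ is subharmonic. Hopf's lemma gives $e_1u>0$ and $e_1v>0$ on the wall. So $T>0$ there.

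On the wall, $A_{22}$ and $B_{22}$ equal its geodesic curvature times $e_1u$ and $e_1v$ respectively. Thus $mB_{22}=aK$, where $a=m\,e_1v/e_1w\in(0,1)$. By (2.2),
$$B_{11}=(1-\tfrac a2)\,n(1-P)R^{-2}-(1-a)T .$$
Hence $e_1P<0$ at wall points where $P\ge1$. A maximum of $P$ that is at least $1$ must therefore be interior.

Since $\Delta_gR=(n+P)/R$, Bochner's formula gives
$$\tfrac12\Delta_gP\ge\langle\nabla v,\nabla P\rangle+nR^{-2}P(P-1).$$
By the strong maximum principle, such an interior maximum would make $P$ constant. But $P=0$ where $R|_{\text{horizon}}$ is largest. ∎

**Lemma 7.** Consider a local solution of (2.1), with $N$ nonconstant, near a point $x$ that may lie on the horizon. If $T\ge0$ near $x$, $P(x)<1$ and $\nabla W(x)\neq0$, then $T(x)>0$.

*Proof.* Direct differentiation and Bochner's formula on $M$ give
$$\nabla T=A\nabla v+B\nabla u-T(\nabla u+\nabla v),$$
$$\tfrac12\Delta_gT=\langle A-du^2,B-dv^2\rangle+T\big(|\nabla u|^2+m|\nabla v|^2-nR^{-2}\big).$$
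Adding $\langle\nabla w,\nabla T\rangle$ and using $A+mB=Kq$, we obtain
$$\tfrac12\Delta_gT+\langle\nabla w,\nabla T\rangle=\langle A,B\rangle+nA(\nabla v,\nabla v)+T(K-mT-nR^{-2}). \tag{3.1}$$

Suppose $T(x)=0$. Then $x$ is a minimum of $T$, and the left side of (3.1) is nonnegative at $x$. This also holds on the horizon, where $\langle\nabla u,\nabla T\rangle$ extends as the second normal derivative of $T$. By (2.2), $K>0$ and $\operatorname{tr}A=0$ at $x$.

We claim that $\nabla N(x)\ne0$. Otherwise $x$ is off the horizon and $\nabla v(x)\neq0$. The leading Taylor term of the analytic function $u-u(x)$ is then a harmonic polynomial in two variables, of degree at least $2$. Its derivative in the direction $\nabla v(x)$ changes sign, contrary to $T\ge0$.

Take an orthonormal frame at $x$ with $e_1$ parallel to $\nabla N$. Then $\nabla v$ is a multiple of $e_2$. On the horizon, $B_{11}=T=0$, so $A_{11}=K>0$. Off the horizon, $\nabla T=0$ gives $A(\nabla u-m\nabla v)=K\nabla u$. Since $A$ is trace-free,
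$$A_{11}=\frac{K|\nabla u|^2}{|\nabla u|^2+m^2|\nabla v|^2}>0 .$$
In both cases the right side of (3.1) equals $-|A|^2/m-nA_{11}|\nabla v|^2<0$. This is a contradiction. ∎

**Lemma 8.** On a cavity solution, at points where $R\le R_1/2$,
$$|\nabla_g^l\mathrm{Rm}|\lesssim R^{-2-l},\qquad|\nabla_g^{l+1}v|\lesssim R^{-1-l}\qquad(l\ge0).$$

*Proof.* Scale so that $R(x)=1$. Since $P<1$, the ball $B(x,\frac12)$ misses the wall, and $R\asymp1$ on it. The curvature components are $K,A,B,T$ and $(1-P)/R^2$. So (2.1) and (2.2) give $|\mathrm{Rm}|\lesssim1+|\nabla_g^2v|$ on the ball.

Let $x'$ maximize $(\frac12-d(x,\cdot))^2|\mathrm{Rm}|$, and put $H=|\mathrm{Rm}|(x')$. If the maximum exceeds $4$, then $|\mathrm{Rm}|\le4H$ on $B(x',H^{-1/2})$. Pull back by $\exp_{x'}$. The resulting Einstein metric has uniformly smooth harmonic coordinates at scale $H^{-1/2}$.

Schauder estimates for $\Delta_gv=ne^{-2v}$, with $|\nabla v|\lesssim1$, give $|\nabla_g^2v|(x')\lesssim H^{1/2}$. Thus $H\lesssim1$, and in either case $|\mathrm{Rm}|(x)\lesssim1$. Elliptic regularity in the same coordinates gives the higher derivatives. ∎

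In particular all covariant derivatives of $K$, $A$ and $v$ on $\Sigma$ are controlled, and $\nabla^2N=NA$ controls those of $N$. The coordinates $(W,z)$ come from the flow of $\nabla W/|\nabla W|^2$, starting on a geodesic. We therefore have:

$(\ast)$ *On a rectangle $[0,W_*]\times I$ where $R\le R_1/2$, bounds for $v$, $\log\ell$ and $\log|\nabla W|$ imply bounds for all their $(W,z)$-derivatives.*

## 4. A priori estimates

If a cavity solution has $T>0$, then $\nabla W\ne0$ everywhere. So $(W,z)\in[0,W_1]\times\mathbb R/h\mathbb Z$ are global coordinates. By (2.4) and Lemma 6,
$$b^2+\beta^2<b,\qquad(1-b)^2+\beta^2<2\varepsilon. \tag{4.1}$$
In particular $0<b<1$, so $N$ and $R$ increase with $W$. Put $R_0(z)=R(0,z)$.

**Lemma 9.** Suppose $T>0$. Fix $z$ and scale so that $R_0(z)=1$. On this gradient line, $\varepsilon\le\min(2,mnW^2)$, and:

(a) where $W\le1$, we have $\varepsilon\asymp W^2$, $R\asymp\ell\asymp|\nabla W|\asymp1$ and $N\asymp W$;

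(b) where $W\ge1$, we have $\varepsilon\asymp1$ and $|X\log(\ell\sqrt\varepsilon)|\le2b$.

*Proof.* Equation (2.6) can be written as $X\log\varepsilon=2-\varepsilon-\mu(1-b^2+\beta^2)$, which is at most $2-\varepsilon$. Since $\varepsilon/W^2=mn$ at the horizon, the first claim follows.

For $W\le1$, (4.1) now gives $1-b+|\beta|\lesssim W$. Hence $X\log(\varepsilon/W^2)$, $Xv$ and $X\log(\ell|\nabla W|)$ are $O(W)$. Integrating against $dw=dW/W$ proves (a).

By (2.6) and (4.1), $X\log\varepsilon\ge\frac12-4\varepsilon$. So $\varepsilon$ stays bounded below for $W\ge1$. The last bound follows from (2.7) and (4.1). ∎

Call a cavity solution **monotone** if $T>0$, it is invariant under $z\mapsto-z$, and
$$j>0\quad\text{for }0<z<h/2,\ 0\le W<W_1 .$$
Then $R$ increases along each level set of $W$ below the wall, from the waist line $z=0$ to the bulge line $z=h/2$.

**Lemma 10.** There is $C_0=C_0(D)$ such that every monotone solution with $R_{\max}=1$ and $R_1\ge C_0$ satisfies:

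(a) $N_1\asymp1$, and $0\le\log(N_1/N)\lesssim W^{-n/m}$ where $W\ge1$;

(b) $|\log\ell|\le C+2\log(1/R_0(z))$. If $\Lambda\le\bar\Lambda$, then, with constants depending also on $\bar\Lambda$,
$$\ell\asymp1,\qquad R\asymp(1+W)^{1/m},\qquad|\nabla W|\asymp(1+W)^{n/m}; \tag{4.2}$$

(c) $R_0(z)\asymp R_{\min}+|z|$ for $|z|\le h/2$, and $h\asymp1$.

*Proof.* (a) By Lemma 9(a), $W_1>1$ if $C_0$ is large. On the bulge line, $\beta=0$ and $Y\beta\le0$. So (2.5) and (2.6) give
$$X\log(b/\varepsilon)\le-n/m .$$
By Lemma 9, $Xu=b\lesssim W^{-n/m}$ on this line for $W\ge1$, and $N\asymp1$ at $W=1$. Integration proves (a) on the bulge line. On each level set of $W$, the function $N=W/R^m$ is smallest on the bulge line. So (a) holds everywhere.

(b) On each gradient line, $N\asymp R_0$ where $W=R_0^{m+1}$. From there to the wall, $\int b\,dw\le C+\log(1/R_0)$ by (a). Now use Lemma 9, together with $R^m=W/N$ and $|\nabla W|=\sqrt{mn}\,W/(R\sqrt\varepsilon)$.

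(c) We first prove a doubling property. There is $H=H(D)$ such that, if $R_1\ge HR_{\max}$,
$$R_0\big(z+HR_0(z)\big)\ge2R_0(z)\quad\text{whenever }0\le z<z+HR_0(z)\le h/2. \tag{4.3}$$

Suppose not. After scaling, we obtain monotone solutions with $R_1\to\infty$ and with $1\le R_0\le2$ on intervals $I_i\subset[0,h/2]$ whose lengths tend to infinity. Fix $W_*$ so large that $\mathcal L$ has a negative Dirichlet eigenvalue on $\{W<W_*\}$ for every uniform string with radius in $[1,2]$.

By Lemma 9 and $(\ast)$, the solutions are smoothly bounded on $[0,2W_*]\times I_i$. On this set $v_z\ge0$ and $\iint v_z\,dz\,dW\le C$. Choose subintervals, with lengths tending to infinity, over which this integral tends to $0$. Centre them and pass to a limit. The limit has $j\equiv0$, so it is a uniform string by Lemma 5.

By (2.8) and Harnack's inequality, the positive functions $j_i/j_i(0,0)$ subconverge. They yield a positive solution $\chi$ of (2.10) on $\{W<2W_*\}\times\mathbb R$. Let $\varphi$ be the Dirichlet ground state on $\{W<W_*\}$, with eigenvalue $-\omega^2$. Then $\varphi\cos\omega z$ also solves (2.10), and it vanishes on the boundary of $\{W\le W_*,\ |z|\le\pi/2\omega\}\subset M$. Its quotient by $\chi$ has a positive interior maximum, contradicting the strong maximum principle. This proves (4.3).

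Set $z_0=0$ and $z_{i+1}=z_i+HR_0(z_i)$ as long as $z_i\le h/2$. By (4.3), $z_{i+1}\le2HR_0(z_i)$. Hence $z\le2HR_0(z)$ on $[0,h/2]$. Since $P<1$, also $R_0(z)\le R_{\min}+z$. This proves the first assertion of (c) and $h\lesssim1$. It also gives $h\ge1$ when $\Lambda\ge2$.

Finally let $\Lambda\le2$. The function $j$ vanishes on the wall, and $|\varepsilon\nabla w|\lesssim1/R$. Test (2.8) with $j$. Also apply Poincaré's inequality in $z$, using (4.2) and $j(W,0)=0$. These give, respectively,
$$\int_M|\nabla j|^2\lesssim\int_MR^{-2}j^2,\qquad\int_Mj^2\lesssim h^2\int_M|\nabla j|^2. \tag{4.4}$$
Since $j\not\equiv0$, it follows that $h\gtrsim1$. ∎

## 5. Global bifurcation in a cavity

We use the following form of the theorems of Crandall–Rabinowitz and Rabinowitz [CR, R], given in [SW, Theorem 4.3].

> Let $\mathcal B$ be a Banach space and $F:(0,\infty)\times\mathcal B\to\mathcal B$ a smooth map. Assume $F(k,x_0)=0$ for all $k$, and that $D_xF$ is everywhere Fredholm of index $0$. Suppose $\ker D_xF(k_1,x_0)$ is spanned by $\dot x\ne0$, and $\partial_kD_xF(k_1,x_0)\dot x\notin\operatorname{im}D_xF(k_1,x_0)$. Then $(k_1,x_0)$ lies in the closure of the set of zeros with $x\neq x_0$. Its connected component in this closure is either noncompact or contains a point $(k,x_0)$ with $k\ne k_1$.

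### The operator

Fix $R_1\ge2$ and $\alpha\in(0,1)$. On $[-1,1]\times\mathbb R/2\pi\mathbb Z$ use the conformal coordinate $\zeta=\rho+i\theta/k$. Let $\mathcal B$ consist of the pairs $x=(G,c)$, where $G\in C^\alpha$ is even in $\rho$ and in $\theta$, and $c\in\mathbb R$. Given $(k,x)$, solve in turn
$$\begin{aligned}
\Delta_0W&=mne^GW,&W(\pm1,\cdot)&=\pm1,\\
\operatorname{div}_0(W\nabla_0v)&=ne^GW,&v(\pm1,\cdot)&=\log R_1,\\
\Delta_0\Omega&=\tfrac{mn}2e^G-\tfrac{m(m+1)}2|\nabla_0v|^2,\quad&\Omega(\pm1,\cdot)&=\log W_\rho(1,\cdot)+c .
\end{aligned}$$

The solution $W\in C^{2,\alpha}$ is odd. By the maximum principle and Hopf's lemma, $W/\rho>0$ and $W_\rho(1,\cdot)>0$. We read the second problem on the solid torus with polar radius $\rho$. There it is uniformly elliptic, with coefficient $W/\rho\in C^{1,\alpha}$. So $v\in C^{2,\alpha}$ and $\Omega\in C^{1,\alpha}$, and both are even. Define
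$$F(k,x)=x-\big(2\Omega-2(m+1)v,\ \ c+v(0,0)+v(0,\pi)\big).$$
The subtracted map is smooth with values in $C^{1,\alpha}\times\mathbb R$. Hence $D_xF$ is Fredholm of index $0$. By bootstrapping, zeros of $F$ are smooth, and convergence of zeros in $(0,\infty)\times\mathcal B$ implies smooth convergence.

**Zeros are cavity solutions.** At a zero, $E=e^G$ and $\mathcal E_1=\mathcal E_2=\mathcal E_3=0$. By (2.3), $\Phi$ is holomorphic. Parity gives $\operatorname{Re}\Phi=0$ at $\rho=0$. Moreover,
$$-\tfrac2k\operatorname{Im}\Phi=W_{\rho\theta}-\Omega_\rho W_\theta-\Omega_\theta W_\rho+m(m+1)Wv_\rho v_\theta, \tag{5.1}$$
and this vanishes at $\rho=1$. So $\Phi^2$ is real on both circles, hence constant. It is $\le0$ on one circle and $\ge0$ on the other, so $\Phi=0$.

At $\rho=0$, (5.1) now says that $|\nabla N|=e^{-\Omega}W_\rho$ is constant. Multiplying $N$ by a constant makes it $1$. With the parities, this makes $g$ smooth across the horizon.

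The uniform string of radius $1$, cut off at $R=R_1$, gives a zero $(k,x_0)$ for every $k$. Here $\rho=s/s_1$ and $z=s_1\theta/k$, where $s_1$ is the distance to the wall, and $x_0$ does not depend on $k$. By Lemma 5, these are the only zeros with $\nabla W\ne0$ and $j\equiv0$. We call them *trivial*.

**Lemma 11.** The kernel and transversality hypotheses hold at $k_1=s_1\omega_1$.

*Proof.* Use $(s,z)$ as conformal coordinates, with $'=\partial_s$. The background has $\Omega=mv$ and $E=R^{-2}$. Consider a Fourier mode $(\dot W,\dot v,\dot\Omega)(s)\cos\nu z$, where $\nu=lk/s_1$ and $l\ge0$ is an integer. Make the invertible substitution
$$\xi=\dot W/W',\qquad\varphi=\dot v-\xi v',\qquad Q=\dot W'-\Omega'\dot W-W'\dot\Omega+m(m+1)Wv'\dot v .$$
Here $\xi$ is odd, and $\varphi,Q$ are even. The background equation $\Phi=0$ gives
$$\gamma:=\dot E/E-\xi E'/E-2\xi'=-2(m+1)b\varphi-2Q/W' .$$
Linearizing $\mathcal E_1$, $\mathcal E_2$ and (2.3) yields
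$$\begin{aligned}
\dot{\mathcal E}_1&=W'(\xi''-\nu^2\xi)-W''\gamma,\\
\dot{\mathcal E}_2&=(W\varphi')'-\nu^2W\varphi+Wv'(\xi''-\nu^2\xi)-nEW\gamma,\\
Q''-\nu^2Q&=\dot{\mathcal E}_1'-\Omega'\dot{\mathcal E}_1+m(m+1)v'\dot{\mathcal E}_2-W'\dot{\mathcal E}_3 .
\end{aligned}$$
The last identity extends to $\nu=0$ by continuity. So the linearized system is equivalent, by transformations independent of $\nu$, to
$$Q''=\nu^2Q,\qquad(\mathcal L+\nu^2)\varphi=\frac{2nb\,Q}{R^2W'},\qquad\xi''-\nu^2\xi=\frac{W''}{W'}\gamma. \tag{5.2}$$
The wall conditions are $\xi=\varphi=0$, together with $Q=0$ if $l\ge1$ and $Q=-W'\dot c$ if $l=0$.

Let $k=k_1$. For $l\ge1$ we get $Q=0$. Then $\varphi=0$ for $l\ge2$, and $\varphi\in\mathbb R\varphi_1$ for $l=1$. In each case $\varphi$ determines $\xi$ uniquely.

The condition $\dot v(0,0)+\dot v(0,\pi)=0$ therefore reduces to $\varphi(0)=0$ in the mode $l=0$. In that mode $Q$ is constant. The variation $(\dot W,\dot v,\dot\Omega)=(W,0,0)$ solves (5.2), with $\varphi_*=-Wv'/W'$ and $Q_*=R^mN'\ne0$. The difference $\varphi-(Q/Q_*)\varphi_*$ is a regular null solution of $\mathcal L$ that vanishes at $s=0$, so it is zero. Since $\varphi_*(s_1)\neq0$, we get $Q=0$, and then $\varphi=\xi=0$ and $\dot c=0$. Thus the kernel is one-dimensional.

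If transversality failed, the system obtained by differentiating (5.2) in $\nu$ along this kernel element would be solvable, with the same wall conditions. Its solution $(\tilde\xi,\tilde\varphi,\tilde Q)$ would have $\tilde Q=0$ and $(\mathcal L+\omega_1^2)\tilde\varphi=-2\omega_1\varphi_1$. Pairing with $\varphi_1$ gives a contradiction. ∎

Let $\mathcal C$ be the resulting component through $p_1=(k_1,x_0)$. Let $\mathcal N$ be the set of zeros that are monotone, possibly after the shift $\theta\mapsto\theta+\pi$.

**Lemma 12.** $\mathcal C\subset\mathcal N\cup\{p_1\}$. In particular, $\mathcal C$ is noncompact.

*Proof.* We show that $\mathcal N\cup\{p_1\}$ meets $\mathcal C$ in a relatively closed and open set.

First suppose that nontrivial zeros converge to a trivial one. By (2.8) and Schauder estimates, $j_i/\|j_i\|_\infty$ subconverges smoothly. The limit gives a nonzero solution $\chi$ of (2.10) that is odd in $\theta$ and vanishes on the wall.

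*Closedness.* A limit of points of $\mathcal N$ has $T\ge0$. It has $\nabla W\ne0$ because $\varepsilon\le2$. So $T>0$ by Lemmas 6 and 7. By the strong maximum principle for (2.8), either the limit lies in $\mathcal N$ or it has $j\equiv0$.

In the second case the limit is trivial, and $\chi$ has one sign for $0<\theta<\pi$. Pairing (2.10) with $\varphi_1\sin\theta$ gives $k=k_1$.

*Openness.* Let nontrivial zeros converge to a point of $\mathcal N\cup\{p_1\}$. They eventually have $T>0$. Up to sign and subsequence, $j_i/\|j_i\|_\infty$ converges to a function that is positive on the open half-period. At $p_1$ this is because $\chi$ must be a multiple of $\varphi_1\sin\theta$.

So the part of the half-period where $j_i<0$ has volume tending to zero. Also, $j_i$ vanishes on the boundary of the half-period. Test (2.8) with the negative part of $j_i$ and use the Sobolev inequality. This shows that $j_i\ge0$ on the half-period for large $i$, and hence $j_i>0$ in its interior.

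Thus all nearby nontrivial zeros lie in $\mathcal N$. By the closedness argument, no other trivial zero near $p_1$ lies in $\mathcal C$. ∎

On $\mathcal C$ we have $R_{\max}R_{\min}=1$, so $R_{\max}=\Lambda^{1/2}$.

**Lemma 13.** Let $\bar\Lambda>1$ and $R_1\ge C_0\bar\Lambda^{1/2}$. Then $\mathcal C\cap\{\Lambda\le\bar\Lambda\}$ is compact. Its component $\mathcal C(R_1,\bar\Lambda)$ through $p_1$ contains a solution with $\Lambda=\bar\Lambda$.

*Proof.* Here constants may depend on $R_1$ and $\bar\Lambda$. By Lemma 10, $(\Sigma,q)$ is uniformly bi-Lipschitz to a fixed flat cylinder. So its conformal modulus, and hence $k$, is bounded above and away from zero.

Normalize $W=1$ on the wall, as in the definition of $F$. By Lemmas 9 and 10, $\varepsilon\le CW^2$. So for $\rho\ge0$,
$$0\le\Delta_0W=(\varepsilon/W)|\nabla_0W|^2\le C|\nabla_0W|^2 .$$
Thus $W$ and $e^{-CW}$ are subharmonic. Comparison with linear functions gives
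$$0\le W\le\rho,\qquad 0\le 1-W\le C'(1-\rho). \tag{5.3}$$

Suppose $\max|\nabla_0W|$ were unbounded. Dilate around maximum points so that the maximum becomes $1$. By $W^{2,p}$ estimates, we obtain a $C^1_{\rm loc}$ limit on a plane or a half-plane that is bounded, subharmonic and nonconstant. Liouville's theorem excludes the plane, and (5.3) excludes the half-plane. So $|\nabla_0W|\le C$.

Consequently $E=\varepsilon|\nabla_0W|^2/(mnW^2)$ and $|\nabla_0v|^2=PE$ are bounded. Fix $\alpha'\in(\alpha,1)$. Then $W$ is bounded in $C^{1,\alpha'}$. On the wall, $W_\rho\ge1$ and $\varepsilon\asymp1$, so $\log E$ is bounded there. Hence $c$ is bounded. Now $\Omega$ has bounded Laplacian and boundary values bounded in $C^{\alpha'}$. So $\Omega$ and $G$ are bounded in $C^{\alpha'}$, which proves compactness.

Suppose the component through $p_1$ missed $\{\Lambda=\bar\Lambda\}$. Then it would lie in a relatively open and closed subset of this compact set that also misses $\{\Lambda=\bar\Lambda\}$. That subset would be compact and open in $\mathcal C$, hence equal to $\mathcal C$. This contradicts Lemma 12. ∎

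## 6. Removing the wall: proof of Theorem 1

**The limit.** Fix $\bar\Lambda$. Represent a point of $\mathcal C(R_1,\bar\Lambda)$ by the number $h$ and the functions $v,\log\ell,\log|\nabla W|$ of $(W,z/h)$, with the waist at $z=0$. Multiply these functions by a cutoff that equals $1$ for $W\le W_1^{1/2}$ and $0$ for $W\ge2W_1^{1/2}$.

By Lemma 10 and $(\ast)$, for large $R_1$ this maps $\mathcal C(R_1,\bar\Lambda)$ continuously into a fixed compact subset of the Fréchet space $\mathbb R\times C^\infty([0,\infty)\times\mathbb R/\mathbb Z)^3$. Along a sequence $R_1\to\infty$, the images converge in the Hausdorff sense to a compact connected set $\mathcal S(\bar\Lambda)$. This set contains the uniform string of length $L_{GL}$ and a point with $\Lambda=\bar\Lambda$.

Put $\mathcal S=\bigcup_{\bar\Lambda=2}^\infty\mathcal S(\bar\Lambda)$. It is connected, and $\Lambda(\mathcal S)=[1,\infty)$.

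Each member is a smooth Ricci-flat metric on $M$, and is complete by (4.2). It has $T\ge0$, $P\le1$, and $j\ge0$ on the half-period. It inherits the estimates of Lemmas 8–10, with $N_1$ replaced by a limit $N_\infty$. By (2.8), either $j>0$ on the open half-period or $j\equiv0$. The first case gives the strict monotonicity in Theorem 1. In the second case the member is uniform.

**Uniform members have length $L_{GL}$.** This is clear for limits of the points $p_1$. Suppose instead that monotone solutions converge to a uniform string of length $2\pi/\omega$. Multiply $j_i$ by a constant so that $\int j_i^2=1$. By (4.4) and $h\lesssim1$, we have $\int R^{-2}j_i^2\gtrsim1$. So a definite part of the mass stays in a compact set, and $j_i$ subconverges to a nonzero limit in $L^2$.

The $\sin\omega z$ coefficient of the corresponding $\chi$ is a positive regular solution of $\mathcal L\varphi=-\omega^2\varphi$. It does not grow exponentially, so it decays exponentially. It is therefore the ground state, and $\omega=\omega_{GL}$.

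**Asymptotics.** Scale so that $R_{\max}=1$. Put $r=(W/N_\infty)^{1/m}$, so that $X=\frac rm\partial_r$. Write $f=O_*(r^{-n})$ if $|\nabla^lf|\lesssim r^{-n-l}$ for all $l$ and all $r\ge C(D)$.

The harmonic function $\log(N/N_\infty)$ is $O(r^{-n})$ by Lemma 10(a). By Lemma 8 and Schauder estimates at scale $r$, it is $O_*(r^{-n})$. The same then holds for $R/r-1$.

Since $|\nabla w|\asymp r^{-1}$ and $|\nabla^lw|\lesssim r^{-l}$ for $l\ge1$, the fields $X,Y$ preserve the class $O_*(r^{-n})$. Hence $b,\beta=O_*(r^{-n})$. By (2.6),
$$(r\partial_r+n)\big(\varepsilon^{-1}-m/n\big)=O(r^{-2n}),$$
so $\varepsilon-n/m=O(r^{-n})$. Differentiating (2.6) repeatedly improves this to $O_*(r^{-n})$. Therefore
$$q_{rr}=(m\varepsilon/n)(R/r)^2=1+O_*(r^{-n}).$$

By (2.7), $X\log(\ell\sqrt\varepsilon)=f$ with $f=O_*(r^{-n})$. So $\ell$ has a positive limit $\ell_\infty(z)$. Write $\partial_z=\ell e_2$, with $e_2$ a unit vector field, and differentiate the integral of $f$. By induction, all $z$-derivatives of $\ell$ converge uniformly, so $\ell_\infty$ is smooth.

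Put $y=\int_0^z\ell_\infty\,dz$, $L=\int_0^h\ell_\infty\,dz$ and $\hat\ell=\ell/\ell_\infty$. Then $q=q_{rr}dr^2+\hat\ell^2dy^2$, and
$$\log\hat\ell=-\tfrac12\log(m\varepsilon/n)-\int_w^\infty f\,dw .$$
Since $\partial_y=\hat\ell e_2$, an $l$-th coordinate derivative of the right side involves at most $l-1$ derivatives of $\hat\ell$. By induction, the $l$-th derivatives of $\log\hat\ell$, and of every $O_*(r^{-n})$ function, are $O(r^{-n-l})$.

So every member of $\mathcal S$ is a black string, and the asymptotic constants depend only on $D$. ∎

## 7. The pinch-off

### Proof of Theorem 2

Scale so that $R_{\max}=1$. The bounds on $N_\infty$, $h$ and $\mathrm{Rm}$ have been proved. We claim that for some $\delta=\delta(D)\in(0,1)$,
$$b\le1-\delta\quad\text{wherever }W\ge R_0(z)^{m+1}. \tag{7.1}$$

Otherwise take members of $\mathcal S$, and points in this region, with $b\to1$. At these points $\varepsilon\asymp1$, so $\beta\to0$ and $P\to0$ by (2.4). Rescale so that $R=1$ at the point, and multiply $N$ by a constant so that $N=1$ there. This preserves (2.1), and $|\nabla N|\asymp1$ at the point.

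By Lemma 8 and $\nabla^2N=NA$, the triples $(q,N,R)$ subconverge smoothly in normal coordinates on a disc of fixed radius. The limit has $T\ge0$. At the centre it has $\nabla R=0$ and $\nabla N\ne0$. This contradicts Lemma 7, and proves (7.1).

In the region of (7.1), $XR\ge\delta R/m\gtrsim|X|$. So $R$ grows at a definite rate with arclength along gradient lines. The remaining initial part of each gradient line has length $\asymp R_0(z)$, by Lemma 9(a). With Lemma 10(c), this gives $d(\cdot,o)\lesssim R$. Also $R_{\min}\le R\le R_{\min}+d(\cdot,o)$. Hence $R\asymp R_{\min}+d(\cdot,o)$.

In the same region, (2.7) and (7.1) give
$$X\log(\ell\sqrt\varepsilon)\le(\mu b-\tfrac1m)\,b\le(1-\delta)Xu .$$
Thus $\ell_\infty(z)\lesssim R_0(z)^{\delta-1}\lesssim|z|^{\delta-1}$. Integrating in $z$ gives $L\lesssim1$. Finally, $R_0\ge\frac12$ on an interval of length $\gtrsim1$, and $\ell_\infty\asymp1$ there by Lemma 10(b). So $L\gtrsim1$. ∎

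### Proof of Theorem 3

We use the following results of Cheeger and Colding [CC1, CC2] on noncollapsed pointed limits $(Z,o)$ of complete Ricci-flat $D$-manifolds.

- Volumes of balls converge.
- If $Z$ contains a line, it splits off a factor $\mathbb R$.
- If $s^{-D}\operatorname{vol}B(o,s)$ is constant, $Z$ is a metric cone with vertex $o$. Hence tangent cones at $o$ are metric cones, and so are tangent cones at infinity when the volume growth is Euclidean.

**Compactness.** By Lemmas 9 and 10, a bounded neighbourhood of the bulge has volume $\gtrsim1$, and it lies at distance $\lesssim1$ from $o$. Bishop–Gromov comparison gives $\operatorname{vol}B(o,s)\gtrsim s^D$ for $s\le1$. By Theorem 2, $|\mathrm{Rm}|\lesssim d(\cdot,o)^{-2}$. So at any scales $s_i\le1$ we obtain noncollapsed subsequential limits, with smooth convergence away from $o$. Call a limit *intermediate* if $R_{\min}\ll s_i\ll1$.

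**The symmetry passes to the limit.** Off the horizon, Bochner's formula gives
$$\tfrac12\Delta_g|\nabla N|^2\ge\langle\nabla u,\nabla|\nabla N|^2\rangle .$$
Since $|\nabla N|=1$ on the horizon and $|\nabla N|\to0$ at infinity, we have $|\nabla N|\le1$. Hence $N\le d(\cdot,o)$.

The Killing fields generating $SO(2)\times SO(m+1)$ are therefore locally bounded, and they subconverge smoothly away from $o$. An intermediate limit thus carries an isometric action fixing $o$. Its metric is locally of the form (1.1), with $R\asymp d(\cdot,o)$. Since $s_i\ll h$, it contains horizon points other than $o$.

Away from $o$, the isotropy group of a limit point fixes a nearby point of the approximating manifold, namely the centre of mass of a small orbit. So the isotropy groups are still conjugate to $SO(m)$ where $N>0$, and to $SO(2)\times SO(m)$ where $N=0$.

**Conical intermediate limits.** Suppose an intermediate limit is a cone with vertex $o$. Its link $\Gamma$ is a closed smooth manifold with $\mathrm{Ric}=m+1$. It is connected, by the splitting theorem. The action preserves $\Gamma$ and has cohomogeneity one on it. By the description of the isotropy groups, $\Gamma=S^2\times S^m$ with metric
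$$d\vartheta^2+\hat N(\vartheta)^2d\tau^2+\hat R(\vartheta)^2g_{S^m},\qquad0\le\vartheta\le\vartheta_1 .$$
Here $\hat R>0$, and $\hat N$ vanishes exactly at the two ends. Smoothness gives $\hat N'(0)=1=-\hat N'(\vartheta_1)$.

Equality of the Ricci curvatures in the $\vartheta$ and $\tau$ directions gives $\hat R'=a\hat N$ for a constant $a$. Suppose $a\ne0$. The remaining Einstein equation integrates to
$$\hat R'^2=f(\hat R),\qquad f(x)=1-x^2-cx^{-n}.$$
The two end values $x_1<x_2$ of $\hat R$ are positive zeros of $f$. This forces $c>0$, so $f'$ is strictly convex. Since $f'(\hat R)=2a\hat N'$, we have $f'(x_1)+f'(x_2)=0$. Then
$$0=\int_{x_1}^{x_2}f'<\tfrac12(x_2-x_1)\big(f'(x_1)+f'(x_2)\big)=0,$$
which is impossible.

So $a=0$. The Einstein equations give $\hat R^2=n/(m+1)$ and $\hat N''=-(m+1)\hat N$. This is the link of (1.2).

**Conclusion.** Let $Z$ be any intermediate limit. Its tangent cones at $o$ and at infinity are metric cones. By a diagonal argument they are also intermediate limits, so all of them equal (1.2). The monotone ratio $s^{-D}\operatorname{vol}B(o,s)$ on $Z$ therefore has the same limit at $0$ and at $\infty$, and is constant. Thus $Z$ is itself a cone, and so equals (1.2). This proves (a).

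For (b), take a limit with $s_i=1$. Its tangent cones at $o$ are intermediate limits, so they equal (1.2). The asymptotic estimates of Section 6 are uniform, and $L\asymp N_\infty\asymp1$, so the asymptotics pass to the limit. ∎
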